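\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\LL}{\mathbb L}
\newcommand{\DD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\Hbar}{\overline{\mathcal H}{}^{w}}
\newcommand{\M}{\mathsf M}
\newcommand{\se}{\mathsf e}
\newcommand{\sff}{\mathsf f}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\Prim}{Prim}
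\DeclareMathOperator{\New}{New}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sgn}{sgn}

\title[A Kac--Moody symmetry of hyperelliptic moduli spaces]
{A Kac--Moody symmetry of the cohomology of moduli spaces of hyperelliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be the standard symplectic local system on the moduli stack of hyperelliptic curves of genus $g$ with a marked Weierstrass point. We consider the primitive intersection cohomology of the weighted projective compactification of this stack, with coefficients in $(\wedge^*V)^{\otimes r}$. We prove that its sum over all $g$ is a representation of a Kac--Moody algebra in the series $\mathfrak{sl}_3$, $\mathfrak{so}_7$, $F_4$, $E_6^{(2)},\ldots$, whose genus-changing generators add and remove a node. We then prove that this representation is completely reducible, and that its summands have characters of Weyl--Kac type. The result is a theory of old and new classes, valid in every genus and for every symplectic local system. For $r=3$ we obtain the minimal representation of $F_4$. As another consequence, every Hodge structure occurring in genus $g$ recurs in genus $g+1$ with the same coefficients, up to Tate twist.
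\end{abstract}

\maketitle

\section{Introduction}

For $g\ge2$ and $n\ge0$, let $\cH_{g,n}$ be the complex moduli stack of smooth hyperelliptic curves of genus $g$ with $n$ marked points. Its rational cohomology is assembled from that of $\cH_g$ with coefficients in the local systems $V_\lambda$. These are attached to the irreducible representations of $\mathrm{Sp}_{2g}$, with $V=V_{(1)}$ given by the first cohomology of the curve. Brandt, Chan and Kannan \cite{BCK} study the weight zero compactly supported cohomology of $\cH_{g,n}$, which is dual to its top weight cohomology. In this paper we study the other end of the weight filtration, the pure cohomology. This is where algebraic cycles, modular forms and more mysterious motives are found. We show that the pure cohomology in different genera is tied together by a large Lie algebra.

For $g\ge1$, let $\cH_g^w$ be the stack of smooth curves
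\[
y^2=x^{2g+1}+a_2x^{2g-1}+\cdots+a_{2g+1},
\]
that is, of hyperelliptic curves with a marked Weierstrass point. It is open in the weighted projective stack $\Hbar_g$ with coordinates $a_2,\ldots,a_{2g+1}$. If $\LL$ is a sum of direct summands of tensor powers of $V$, we write
\[
\Prim(g,\LL)\subset IH^*(\Hbar_g;\LL)
\]
for the primitive part of intersection cohomology, in the sense of the hard Lefschetz theorem. For $g=0$ we put $V=0$ and $\Prim(0,\QQ)=\QQ$. Up to Tate twist, every simple Hodge structure in $W_kH^k(\cH_{g,n};\QQ)$ occurs in one of these groups (Remark \ref{rem:pure}). For $r\geq 1$, define
\[
\M_r:=\bigoplus_{g\ge0}\ \bigoplus_{k_1,\ldots,k_r\ge0}
\Prim\left(g,\wedge^{k_1}V\otimes\cdots\otimes\wedge^{k_r}V\right).
\]
By Howe duality \cite{How}, the Lie algebra $\mathfrak{sp}_{2r}$ acts on $(\wedge^*V)^{\otimes r}$, and the multiplicity spaces are the $V_\lambda$ with $\lambda_1\le r$. So $\mathfrak{sp}_{2r}$ acts on $\M_r$, one genus at a time. Let $\fg_r$ be the Kac--Moody algebra with Chevalley generators $e_i,h_i,f_i$ and Dynkin diagram
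\[
\underset{0}{\circ}\ \text{---}\ \underset{1}{\circ}\Longrightarrow
\underset{2}{\circ}\ \text{---}\ \cdots\ \text{---}\ \underset{r}{\circ}.
\]
The nodes $1,\ldots,r$ give $\mathfrak{sp}_{2r}$. For $r=1,2,3,4$ the type of $\fg_r$ is $A_2$, $B_3$, $F_4$, $E_6^{(2)}$, and for $r\ge5$ it is indefinite.

\begin{thmA}
The action of $\mathfrak{sp}_{2r}$ on $\M_r$ extends to an action of $\fg_r$. The generator $f_0$ raises the genus by one, $e_0$ lowers it by one, and $h_0$ acts by $\frac12\sum k_i-2g-\frac32$. The action respects Hodge structures up to Tate twist.
\end{thmA}

Our second result describes $\M_r$ as a representation. Write $\lambda_1'\ge\lambda_2'\ge\cdots$ for the column lengths of $\lambda$, and regard $V_\lambda$ as a summand of $\bigotimes_i\wedge^{\lambda_i'}V$. We call
\[
\New(g,\lambda):=\Prim(g,V_\lambda)\cap\ker e_0
\]
the space of \emph{new classes}; it does not depend on $r\ge\lambda_1$. Let $\mu_{g,\lambda}$ be its weight, given in \eqref{eq:weight} below, and let $L(\mu)$ be the irreducible $\fg_r$-module of highest weight $\mu$. Let $W'$ be the subgroup of the Weyl group generated by $s_1,\ldots,s_r$ and $s_0s_1s_2s_1s_0$, and let $R=e^\rho\prod_{\gamma>0}(1-e^{-\gamma})^{\operatorname{mult}\gamma}$ be the Weyl--Kac denominator.

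\begin{thmB}
Let $r\ge2$. Then $\M_r$ is completely reducible, and
\[
\M_r\cong\bigoplus_{g\ge0}\ \bigoplus_{\lambda_1\le r}\New(g,\lambda)\otimes L(\mu_{g,\lambda}).
\]
If $\New(g,\lambda)\ne0$, then $|\lambda|$ is even,
\begin{equation}\label{eq:range}
\lambda_3'+\lambda_4'+\cdots\ \ge\ 2g-1,
\end{equation}
and
\[
\ch L(\mu_{g,\lambda})=R^{-1}\sum_{w\in W'}\sgn(w)\,e^{w(\mu_{g,\lambda}+\rho)}.
\]
\end{thmB}

Thus, once a motive has appeared as a new class, Theorem B counts all of its descendants, in all higher genera and with all coefficients. For example, each level one cusp form of weight $k+2$ gives new classes with $g=1$ and $\lambda=(k)$. Recall that the \emph{inner cohomology} is the image of $H_c^*$ in $H^*$.

\begin{corC}\leavevmode
\begin{enumerate}
\item For all $g$ and $\lambda$, the operator $f_0$ embeds $\Prim(g,V_\lambda)$ into $\Prim(g+1,V_\lambda)$.
\item The modules $\M_2$ and $\M_3$ are irreducible, and $\M_3$ is a minimal representation of $F_4$. The module $\M_4$ is a direct sum of copies of one irreducible module, up to shifts in the genus.
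\item The inner cohomology of $\cH_g$ with coefficients in $V_\lambda$ is a subquotient of $\New(g,\lambda)$. In particular, it vanishes unless \eqref{eq:range} holds.
\end{enumerate}
\end{corC}

To prove Theorem A, we work with the fiber powers of the universal curve $y^2=F(x)$ over the space of all monic polynomials $F$. The map $F\mapsto F\cdot(x-p)^2$ adds a node, and we define $e_0$ and $f_0$ by pulling back and pushing forward along it. The fiber powers are very singular, and their local intersection cohomology is the unknown $\M_r$ itself. However, a bound on the degrees of the stalks (Section \ref{sec:fiber}) reduces each relation to a calculation at general points. These calculations occupy Sections \ref{sec:node} and \ref{sec:action}. In Section \ref{sec:decomp} we combine the action with functional equations for its character to prove Theorem B.

We do not compute the spaces $\New(g,\lambda)$ in the range \eqref{eq:range}, so our results stop short of a formula for all Betti numbers. We also do not construct an action on the weight zero cohomology of \cite{BCK}.

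\subsection{Related work on the cohomology of $\cH_{g,n}$}
Tommasi computed the cohomology of $\cH_{g,n}$ for $n\le3$; see \cite{BCK}. The weight zero Euler characteristic is the subject of \cite{BCK}. Work of Petersen and Tommasi, reported in \cite[\S1.4]{GH}, relates the individual weight zero groups to configuration spaces of wedges of circles. Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW} compute the stable cohomology with coefficients in $V_\lambda$, and Miller, Patzt, Petersen and Randal-Williams \cite{MPPRW} prove a stable range independent of $\lambda$. Theorems A and B concern all degrees and all $\lambda$, and most of the classes involved are unstable.

\subsection{Relation to point-counting}
Bergstr\"om \cite{Ber} found recursions in $g$ for the point counts of $\cH_{g,n}$. Diaconu, Goldfeld and Hoffstein \cite{DGH} proposed studying the $r$th moment of quadratic $L$-functions through a multiple Dirichlet series. Its group of functional equations is the Weyl group of a star with $r$ legs. Diaconu and Pa\c sol \cite{DP} constructed such a series over function fields from moduli of hyperelliptic curves, and Sawin \cite{Saw} expressed it through intersection complexes. Our Proposition \ref{prop:FE} is a form of its known functional equations \cite{DP,Whi,SW}. What is new here is the action of a Lie algebra on the cohomology groups themselves, and the resulting decomposition.

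\subsection{Relation to geometric representation theory}
Our operators and the proof of their commutation relation are modeled on those of Nakajima \cite{Nak} and Grojnowski \cite{Gro}. See Rennemo \cite{Ren} for Hilbert schemes of singular curves, and \cite{FFKM} for an action on the intersection cohomology of quasimap spaces. Our complexes are related to small quantum groups at a fourth root of unity \cite{BFS,KS}. In finite type, Lusztig's quantum Frobenius \cite{Lus} therefore suggests that a Lie algebra should act. This was a guide for us, but no quantum groups are used below.

\section{Fiber powers of the universal curve}\label{sec:fiber}

In this section we express $\Prim(g,V^{\otimes n})$ through the intersection complex of a fiber power of the universal curve, and we bound the degrees of the stalks (Lemma \ref{lem:push}).

We use perverse sheaves \cite{BBD}, their equivariant version \cite{BL}, and mixed Hodge modules \cite{Sai}, with rational coefficients. Tate twists are suppressed. The intersection complex $\cI_X(\LL)$ is normalized to equal $\LL$ in degree $0$ on a dense open set, and $\cI_X=\cI_X(\QQ)$. We write $\DD$ for Verdier duality.

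\subsection{Equivariant intersection cohomology}
Let $A_d$ be the affine space of monic polynomials $F(x)$ of degree $d$. The group $T=\CC^\times$ acts on the family $y^2=F(x)$, with weights $2$ on $x$ and $d$ on $y$. Let $\hbar\in H_T^2(\mathrm{pt})$ be the Euler class of the $x$-line.

\begin{lemma}\label{lem:cone}
For $d=2g+1$ there are natural isomorphisms
\[
IH_T^*(A_d;\LL)\cong\Prim(g,\LL)\otimes\QQ[\hbar],\qquad IH^*(A_d;\LL)\cong\Prim(g,\LL).
\]
\end{lemma}

\begin{proof}
We may assume $g\ge1$. Translation in $x$ splits off a factor $\A^1$ from $A_d$, leaving the cone $\A^{2g}$ over $\Hbar_g$. The costalk of the intersection complex at its vertex lies in degrees $\ge2g+1$, so
\begin{equation}\label{eq:cone}
IH_T^k(A_d;\LL)\cong IH^k(\Hbar_g;\LL)\qquad\text{for }k\le2g-1.
\end{equation}
By hard Lefschetz, $\hbar$ is injective on $IH_T^k$ for $k\le2g-2$. The group $IH^k(A_d;\LL)$ is a stalk at the vertex, so it vanishes for $k\ge2g$. The Gysin sequence now shows that $\hbar$ is injective in all degrees, with cokernel $IH^*(A_d;\LL)$. By \eqref{eq:cone}, the primitive classes map isomorphically onto this cokernel.
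\end{proof}

So a $\QQ[\hbar]$-linear map of equivariant groups gives a map of primitive groups, on setting $\hbar=1$. Note also that $-1\in T$ acts trivially on $A_d$ and by $-1$ on $V$. Hence $\Prim(g,V^{\otimes n})=0$ for odd $n$.

\subsection{Local structure}
For $d\ge1$ and $n\ge0$, let
\[
Y_{d,n}=\{(F,x_1,y_1,\ldots,x_n,y_n)\in A_d\times\A^{2n}: y_a^2=F(x_a)\text{ for all }a\}.
\]
This variety is irreducible of dimension $d+n$. It carries an action of $S_n$, and involutions $\iota_a\colon y_a\mapsto-y_a$. To a point $w\in Y_{d,n}$ we attach the divisor
\[
D(w)=\operatorname{div}(F)+[x_1]+\cdots+[x_n]
\]
on $\A^1$. Let $s(w)$ be the number of points in its support, let $\nu(w)$ be the number of those with multiplicity at least two, and put $\|w\|=s(w)+\nu(w)$. The locus $s(w)=s$ has dimension at most $s$.

For $z$ in the support of $D(w)$, let $d_z$ be the multiplicity of $z$ as a root of $F$, and let $n_z$ be the number of $x_a$ equal to $z$. Near $w$ we can factor $F$ according to its clusters of roots, and divide each $y_a$ by the square root of a unit. This gives an isomorphism of analytic germs
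\begin{equation}\label{eq:factor}
(Y_{d,n},w)\cong\prod_z(Y_{d_z,n_z},w_z),
\end{equation}
where a factor with $d_z=0$ is a smooth germ of dimension $n_z$.

\begin{lemma}\label{lem:stalk}
The stalk of $\cI_{Y_{d,n}}[d+n]$ at $w$ lies in degrees $\le-\|w\|$. If $d_z=4$ and $n_z\le2$ for some $z$, it lies in degrees $<-\|w\|$.
\end{lemma}

\begin{proof}
The stalk is the tensor product of the corresponding stalks for the factors in \eqref{eq:factor}. On a variety of positive dimension, the perverse intersection complex has stalks in degrees $\le-1$. Translation splits off a factor $\A^1$ from $Y_{d_z,n_z}$, so the bound improves to $-2$ if $d_z+n_z\ge2$. If $d_z=4$ and $n_z\le2$, then adding $(b_1x+b_0)\prod(x-x_a)$ to $F$ splits off a factor $\A^2$, so the bound improves to $-3$.
\end{proof}

\subsection{Symplectic coefficients}
Let $d$ be odd, and let $\pi\colon Y_{d,m+n}\to Y_{d,m}$ forget the last $n$ points. A superscript $-$ denotes the summand on which the last $n$ involutions all act by $-1$.

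\begin{lemma}\label{lem:push}
We have
\[
(R\pi_!\cI_{Y_{d,m+n}})^-[n]\cong(R\pi_*\cI_{Y_{d,m+n}})^-[n]\cong\cI_{Y_{d,m}}(V^{\otimes n}).
\]
The stalk of $\cI_{Y_{d,m}}(V^{\otimes n})[d+m]$ at $w$ lies in degrees $\le-\|w\|$. The inequality is strict if $n\le2$ and $F$ has a root of multiplicity four that is not one of the $x_a$.
\end{lemma}

\begin{proof}
Compactify the universal curve by its section at infinity. Along this section the curve is smooth over $A_d$, and the involution acts trivially on the cohomology of a punctured transverse disc. So the first two complexes agree. Call this complex $\cK$; then $\cK[d+m]$ is Verdier self-dual.

The fiber of $\pi$ over $w$ is $C^n$, where $C$ is the affine curve $y^2=F(x)$. Let $C^\circ\subset C$ be the locus $y\ne0$. Partition $C^n$ into pieces isomorphic to $(C^\circ)^k$, on which the other $n-k$ points lie over fixed roots of $F$. Forgetting the $k$ free points is a smooth map along such a piece. It sends the piece to a single point $w'\in Y_{d,m+n-k}$, and $\|w'\|\ge\|w\|$. By Lemma \ref{lem:stalk}, the perverse intersection complex is therefore constant on the piece, in degrees $\le-\|w\|-k$. Since $d$ is odd, $C^\circ$ is irreducible, and so $H_c^*((C^\circ)^k)^-$ lies in degree $k$. This proves the stated bound for $\cK$. The strict bound follows in the same way.

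We have $\nu(w)\ge1$ outside the open set where $D(w)$ is reduced. So $\cK[d+m]$ satisfies the strict support condition there, and by self-duality it is an intermediate extension from that open set. On the open set, $\cK=V^{\otimes n}$.
\end{proof}

\begin{remark}\label{rem:pure}
Decomposing under the involutions and applying Lemma \ref{lem:push} gives
\[
IH_T^k(Y_{d,n})\cong\bigoplus_{S\subset\{1,\ldots,n\}}IH_T^{k-|S|}(A_d;V^{\otimes|S|}).
\]
This group surjects onto $W_kH^k$ of every smooth open substack of $[Y_{d,n}/T]$. For $d=2g+1$, one such substack is a line bundle over a finite \'etale cover of $\cH_{g,n}$. So $W_kH^k(\cH_{g,n};\QQ)$ is a subquotient.
\end{remark}

\section{Adding and removing a node}\label{sec:node}

In this section we construct the operators that change the genus, and compute their commutator (Proposition \ref{prop:comm}). Throughout, $d$ is odd.

\subsection{The operators}
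Put $B=Y_{d,n}\times\A^1$, and define
\[
\phi\colon B\to Y_{d+2,n},\qquad
((F,x_a,y_a),p)\mapsto\left(F\cdot(x-p)^2,\ x_a,\ y_a(x_a-p)\right).
\]
This map is finite and $T$-equivariant. It is birational onto the zero locus of the discriminant.

\begin{lemma}\label{lem:u}
A morphism $\phi^*\cI_{Y_{d+2,n}}(V^{\otimes j})\to\cI_B(\LL)$ is determined by its restriction to a dense Zariski open set. The same holds over any analytic open subset of $B$. There is a unique morphism
\[
u\colon\phi^*\cI_{Y_{d+2,n}}\to\cI_B
\]
which is generically the identity of $\QQ$. It is equivariant for $T$, $S_n$ and the $\iota_a$.
\end{lemma}

\begin{proof}
We have $\nu\ge1$ on the image of $\phi$. So by Lemma \ref{lem:push}, the source lies in ${}^pD^{\le0}$ after a shift by $\dim B$. A morphism thus factors through ${}^p\!H^0$ of the shifted source. Its image is a subobject of an intermediate extension, so it vanishes if it vanishes generically.

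The mixed Hodge module ${}^p\!H^0(\phi^*\cI[\dim B])$ has weights $\le\dim B$. Its quotient of weight $\dim B$ is semisimple and generically constant of rank one, so it has $\cI_B[\dim B]$ as a summand. This gives $u$; compare \cite{BBFGK}. A morphism between $T$-equivariant perverse sheaves is equivariant because $T$ is connected. The remaining equivariance follows from uniqueness.
\end{proof}

Let $v\colon\cI_B\to\phi^!\cI_{Y_{d+2,n}}[2]$ be the Verdier dual of $u$. Where both spaces are smooth, $u$ and $v$ are the usual pullback and Gysin morphisms. Since $IH_T^*(B)=IH_T^*(Y_{d,n})$, they induce $\QQ[\hbar]$-linear maps
\[
\se\colon IH_T^k(Y_{d+2,n})\to IH_T^k(Y_{d,n}),\qquad
\sff\colon IH_T^k(Y_{d,n})\to IH_T^{k+2}(Y_{d+2,n}).
\]
These are morphisms of Hodge structures up to Tate twist. We set $\se=0$ on $IH_T^*(Y_{1,n})$.

\subsection{The commutator}
We will use the following criterion twice.

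\begin{lemma}\label{lem:generic}
Let $\cF$ be an equivariant constructible complex on a $T$-variety $Z$. Suppose that $Z$ is a finite disjoint union of constructible pieces $S$, and that $\cF|_S$ lies in degrees $\le-2\dim S$. Suppose that the inequality is strict for the pieces outside an open union of pieces $Z^\circ$. Then $H_T^0(Z,\DD\cF)\to H^0(Z^\circ,\DD\cF)$ is injective.
\end{lemma}

\begin{proof}
The group $H^j(Z,\DD\cF)=H_c^{-j}(Z,\cF)^\vee$ vanishes for $j<0$, so $H_T^0=H^0$. The kernel of restriction is a quotient of $H_c^0(Z\smallsetminus Z^\circ,\cF)^\vee=0$.
\end{proof}

\begin{proposition}\label{prop:comm}
On $IH_T^*(Y_{d,n})$ we have
\[
\se\sff-\sff\se=\hbar\Big(4d+2-n+\sum_{a=1}^n\iota_a\Big).
\]
\end{proposition}

\begin{proof}
Put $Y=Y_{d,n}$ and $N=d+n$. Let $Z=B\times_{Y_{d+2,n}}B$, with projections $q_1,q_2$ and diagonal $\Delta$. Base change and duality give
\[
\Ext_T^2(\phi_*\cI_B,\phi_*\cI_B)=H_T^0(Z,\DD\cF),\qquad
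\cF=q_1^*\cI_B\otimes q_2^*\cI_B[2N].
\]
Elements of this group act on $IH_T^*(B)=IH_T^*(Y)$.

\smallskip\noindent\emph{Step 1: three correspondences.}
The composite $uv$ is an element of this group, and it acts by $\se\sff$.

For $d\ge3$, there are two maps $Y_{d-2,n}\times\A^2\to B$, which send $(w,p,p')$ to $(\phi(w,p'),p)$ and to $(\phi(w,p),p')$. They have the same composite with $\phi$. Pulling back along the first by $u$ and pushing forward along the second by $v$ gives an element $\tau$, which acts by $\sff\se$. For $d=1$ put $\tau=0$.

Finally, let $i_a\colon Y\to B$ be the section $w\mapsto(w,x_a)$. Then $\phi i_a=\phi i_a\iota_a$. Restricting to this section, applying $\iota_a$, and pushing forward gives an element $\kappa_a$. The normal bundle of the section has Euler class $\hbar$, so $\kappa_a$ acts by $\hbar\iota_a$.

\smallskip\noindent\emph{Step 2: the element $\xi=uv-\tau-\sum_a\kappa_a$ vanishes on $Z\smallsetminus\Delta$.}
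Take a point $((w_1,p),(w_2,p'))$ of $Z\smallsetminus\Delta$, with image $w\in Y_{d+2,n}$, and put $s=s(w)$. We have
\[
D(w)=D(w_1)+2[p]=D(w_2)+2[p'].
\]
By Lemma \ref{lem:stalk}, the stalk of $\cF$ lies in degrees $\le-\|w_1\|-\|w_2\|$. We claim that $\|w_1\|+\|w_2\|\ge2s$, with equality only if $s=N$.

Suppose first that $p\ne p'$. Then $p'$ is a multiple point of $D(w_1)$, and $s(w_1)\ge s-1$. Hence $\|w_1\|\ge s$. Equality requires that $p$ is not in the support of $D(w_1)$, and that $p'$ is its only multiple point. The same holds for $w_2$, with $p$ and $p'$ exchanged. If both equalities hold, then $D(w)$ is $2[p]+2[p']$ plus a disjoint reduced divisor, so $s=N$.

Suppose next that $p=p'$. Then $w_1$ and $w_2$ can differ only in the signs of those $y_a$ with $x_a=p$, and there is at least one such $a$. Hence $s(w_1)=s(w_2)=s$. Equality requires that $D(w_1)$ is reduced, so again $s=N$. This proves the claim.

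By Lemma \ref{lem:generic}, it is enough to show that $\xi$ vanishes on the open set $Z^\circ=\{s=N\}$ of $Z\smallsetminus\Delta$. This set is the disjoint union of a part $Z'$, where $p\ne p'$, and parts $Z_a$, where $p=p'=x_a$ and $w_2=\iota_aw_1$. At each of these points $Y_{d+2,n}$ is smooth, and the two branches of $\phi$ are smooth divisors meeting transversally. For $Z'$ this follows from \eqref{eq:factor}. For $Z_a$, the relevant factor is
\[
Y_{2,1}=\{y_a^2=(x_a-b)^2+b'\}\cong\A^3,
\]
and the branches are $y_a=\pm(x_a-b)$. So $uv$ has multiplicity one on all of $Z^\circ$. The restrictions of $\tau$ and $\kappa_a$ are the fundamental classes of $Z'$ and $Z_a$. Hence $\xi$ vanishes on $Z^\circ$.

\smallskip\noindent\emph{Step 3: $\xi$ acts by a rational multiple of $\hbar$.}
By Step 2, $\xi$ comes from a class with support on $\Delta$, that is, from an element $\eta\in\Ext_T^2(\cI_B,\cI_B)$. Let $o$ be the vertex of the cone $Y$. The complex $R\mathcal Hom(\cI_B,\cI_B)$ is pulled back from an equivariant complex on $Y$. So its non-equivariant cohomology maps isomorphically to its stalk at $(o,1)$.

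Near the corresponding point of $\Delta$ we have $Z=\Delta$, and $\tau$ and the $\kappa_a$ are supported away from that point. By \eqref{eq:factor}, the map $\phi$ is locally the product of the identity of $Y$ with the inclusion of a smooth curve in $A_2$. By Lemma \ref{lem:u}, $u$ and $v$ are locally the pullback and Gysin morphisms for this product. Their composite is the Euler class of the normal bundle, which vanishes locally.

Thus $\eta$ vanishes non-equivariantly. By the Gysin sequence, it lies in $\hbar\cdot\Hom(\cI_B,\cI_B)=\QQ\hbar$.

\smallskip\noindent\emph{Step 4: the constant.}
We now know that $\se\sff-\sff\se=\hbar(C+\sum\iota_a)$ for some $C\in\QQ$. We evaluate this on $1\in IH_T^0$. The discriminant of a polynomial of degree $d+2$ is homogeneous of degree $(d+2)(d+1)$ in the roots. Outside a closed subset of codimension two, $Y_{d+2,n}$ is smooth and $\phi$ is an isomorphism onto the divisor of the discriminant. Restriction to the complement of such a subset is injective on $IH_T^2$. Hence $\sff(1)=(d+2)(d+1)\hbar$. Since $\se(1)=1$ in positive genus, we find
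\[
C+n=(d+2)(d+1)-d(d-1)=4d+2.\qedhere
\]
\end{proof}

By Lemma \ref{lem:push}, the morphisms $u$ and $v$ push forward to morphisms between the complexes $\cI(V^{\otimes n})$, which we denote by the same letters. In particular, $\se$ and $\sff$ act on $\bigoplus_gIH_T^*(A_{2g+1};V^{\otimes n})$ and commute with $S_n$. There $\iota_a=-1$, so
\begin{equation}\label{eq:comm}
\se\sff-\sff\se=(8g+6-2n)\hbar.
\end{equation}

\section{The action of $\fg_r$}\label{sec:action}

In this section we determine how $\se$ and $\sff$ interact with the symplectic form, and deduce Theorem A. Let $c\colon V^{\otimes(n+2)}\to V^{\otimes n}$ contract the last two factors, and let $\theta\colon V^{\otimes n}\to V^{\otimes(n+2)}$ be the dual insertion.

\subsection{Relations with the symplectic form}
Let $C_0$ be a curve $y^2=F_0(x)$ whose only singularity is one node. Write $V$ for the cohomology of a nearby smooth curve, and $\delta\in V$ for the vanishing cycle. The normalization of $C_0$ has cohomology $\delta^\perp/\QQ\delta$. Choose a nondegenerate plane $H\subset V$ containing $\delta$, and identify $\delta^\perp/\QQ\delta$ with $H^\perp$. The stalk of $\cI(V^{\otimes n})$ at $F_0$ is the space of monodromy invariants in $V^{\otimes n}$.

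\begin{lemma}\label{lem:proj}
On this stalk, $u$ is the restriction of the $n$th tensor power of the orthogonal projection $V\to H^\perp$.
\end{lemma}

\begin{proof}
Restrict to a disc through $F_0$ transverse to the discriminant. Let $\Psi$ be the perverse sheaf of nearby cycles on $C_0$, with its monodromy filtration $M$. Then $\gr_{\pm1}^M\Psi$ are supported at the node, and $\gr_0^M\Psi=\cI_{C_0}[1]$. The anti-invariant cohomology of these three pieces lies in degree zero, and gives the graded pieces of the filtration $\QQ\delta\subset\delta^\perp\subset V$.

The nearby cycles on $C_0^n$ are $\Psi^{\boxtimes n}$, and their monodromy filtration is the tensor product filtration. The restriction to $C_0^n$ of the intersection complex of the fiber power, shifted by $n$, is the kernel $K$ of the logarithm of monodromy. The composite
\[
K\subset M_0(\Psi^{\boxtimes n})\to(\gr_0^M\Psi)^{\boxtimes n}=\cI_{C_0^n}[n]
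\]
is generically the identity, so it equals $u$, as in Lemma \ref{lem:u}. On anti-invariant cohomology, the last arrow becomes the projection $M_0(V^{\otimes n})\to(\gr_0^MV)^{\otimes n}$. In terms of the splitting $V=H\oplus H^\perp$, this is the stated map.
\end{proof}

\begin{proposition}\label{prop:serre}
On $\bigoplus_{g,n}IH_T^*(A_{2g+1};V^{\otimes n})$ we have
\[
[\se,\theta]=0,\qquad[\sff,c]=0,\qquad[\se,[\se,c]]=0,\qquad[\sff,[\sff,\theta]]=0.
\]
\end{proposition}

\begin{proof}
We prove the first and third identities for morphisms of complexes. The other two are their Verdier duals, because duality exchanges $u$ with $v$, and exchanges $\theta$ with $c$ up to a sign independent of $g$.

The projection $V\to H^\perp$ takes the symplectic tensor of $V$ to that of $H^\perp$. By Lemma \ref{lem:proj}, $u\theta$ and $\theta u$ agree generically. By Lemma \ref{lem:u}, they are equal.

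For the third identity, we represent only the two contracted factors by a local system, and represent the other $m$ factors by marked points. Put $Y=Y_{d,m}$ and $N=d+m$, and let $\Phi\colon Y\times\A^2\to Y_{d+4,m}$ add nodes at $p$ and $p'$. Let $\cK=\cI_{Y_{d+4,m}}(V^{\otimes2})$. Write $u_p$ and $u_{p'}$ for the morphisms that remove the respective nodes, and consider
\[
\sigma=u_pu_{p'}c-u_p\,c\,u_{p'}-u_{p'}\,c\,u_p+c\,u_pu_{p'}\colon\ \Phi^*\cK\to\cI_{Y\times\A^2}.
\]
On the anti-invariant part of cohomology, $\sigma$ induces $[\se,[\se,c]]$. It is an element of $H_T^0(Y\times\A^2,\DD\cF)$, where $\cF=\Phi^*\cK\otimes\cI_{Y\times\A^2}[2N+4]$.

Let $w'=\Phi(w,p,p')$. By Lemma \ref{lem:push}, the stalk of $\cF$ at $(w,p,p')$ lies in degrees $\le-\|w'\|-\|w\|$. A point in the support of $D(w')$ but not of $D(w)$ is a multiple point, so $s(w)+\nu(w')\ge s(w')$. Hence
\[
\|w'\|+\|w\|\ge2s(w').
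\]
Equality holds only if $D(w)$ is reduced and avoids $p$ and $p'$. If in addition $p=p'$, then the strict bound of Lemma \ref{lem:push} applies. By Lemma \ref{lem:generic}, it therefore suffices to show that $\sigma$ vanishes on the open set where $D(w)+[p]+[p']$ is reduced.

There the curve has exactly two nodes. Choose an orthogonal decomposition $V=V''\oplus H_p\oplus H_{p'}$, with the two vanishing cycles in the two planes. Write $c=c''+c_p+c_{p'}$ accordingly. By Lemma \ref{lem:proj},
\[
\sigma=(c''+c_p+c_{p'})-(c''+c_p)-(c''+c_{p'})+c''=0.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem A}
The Chevalley generators of $\mathfrak{sp}_{2r}$ act on $\bigoplus\wedge^{k_1}V\otimes\cdots\otimes\wedge^{k_r}V$ as follows. The operator $f_1$ multiplies the first factor by the symplectic tensor, and $e_1$ is the corresponding contraction. For $j\ge2$, the operator $f_j$ moves a vector from factor $j-1$ to factor $j$, and $e_j$ moves one back. We have $h_1=g-k_1$ and $h_j=k_{j-1}-k_j$.

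Put $n=\sum k_i$, and regard these local systems as summands of $V^{\otimes n}$. Then $e_j$ and $f_j$ lie in $\QQ[S_n]$ for $j\ge2$. The operators $e_1$ and $f_1$ are $c$ and $\theta$, composed with elements of such group algebras. All of these elements are independent of $g$.

Set $\hbar=1$, and define operators on $\M_r$ by
\[
e_0=-\tfrac14\se,\qquad f_0=\sff,\qquad h_0=\tfrac n2-2g-\tfrac32.
\]
Let $\alpha_0,\ldots,\alpha_r$ be the simple roots, and put $\gamma_i=\alpha_1+2(\alpha_2+\cdots+\alpha_i)$. Fix a rational weight $\Lambda$ with $\Lambda(h_0)=-\frac32$ and $\Lambda(h_j)=0$ for $j\ge1$. Let the Cartan subalgebra act on the summand indexed by $(g;k_1,\ldots,k_r)$ through the weight
\begin{equation}\label{eq:weight}
\Lambda-g\alpha_0-\tfrac12\sum_ik_i\gamma_i.
\end{equation}
This agrees with the formulas for the $h_j$, and it gives $e_j$ and $f_j$ the weights $\pm\alpha_j$. The weight $\mu_{g,\lambda}$ of the introduction is \eqref{eq:weight} with $k_i=\lambda_i'$.

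By \cite[Theorem 9.11]{Kac}, it remains to check the Chevalley--Serre relations that involve the node $0$. Equation \eqref{eq:comm} gives $[e_0,f_0]=h_0$. For $j\ge2$, the operators $e_0,f_0$ commute with $e_j,f_j$ by $S_n$-equivariance. Proposition \ref{prop:serre} gives
\[
[e_0,f_1]=[f_0,e_1]=0,\qquad(\ad e_0)^2e_1=(\ad f_0)^2f_1=0.
\]
Finally, the linear maps from the genus $g$ part of $\M_r$ to the genus $g-1$ part form a finite-dimensional module for $e_1,h_1,f_1$. In this module, $e_0$ has weight $-1$ and is killed by $f_1$. Hence $(\ad e_1)^2e_0=0$, and similarly $(\ad f_1)^2f_0=0$. All of the generators come from morphisms of Hodge structures, up to Tate twist. \qed

\section{Old and new classes}\label{sec:decomp}

In this section we prove Theorem B and Corollary C. We first show that $R\cdot\ch\M_r$ is anti-invariant under $W'$. We then show that this restricts the composition factors of $\M_r$ so much that there are no extensions between them.

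\subsection{Functional equations}
We now allow $d\ge0$ to have either parity. On $A_d\times\prod A_{k_i}$, with points $(F,G_1,\ldots,G_r)$, consider the rank one local system of square roots of $\prod_i\operatorname{Res}(F,G_i)$. Let $m(d;k_1,\ldots,k_r)$ be the total dimension of its intersection cohomology. This number is symmetric in the $k_i$. For $d=2g+1$ we have
\begin{equation}\label{eq:m}
m(d;k_1,\ldots,k_r)=\dim\Prim\left(g,\wedge^{k_1}V\otimes\cdots\otimes\wedge^{k_r}V\right).
\end{equation}
Indeed, $A_d\times\prod A_{k_i}$ is the quotient of $Y_{d,n}$ by $(\ZZ/2)^n\rtimes\prod S_{k_i}$. Our local system corresponds to the character by which this group acts on $y_1\cdots y_n$. So \eqref{eq:m} follows from Lemmas \ref{lem:cone} and \ref{lem:push}; the exterior powers come from the Koszul sign rule.

The next proposition is a form of the functional equations in \cite{DP,Whi,SW}. We include a proof, by the Fourier transform method of \cite{SW}.

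\begin{proposition}\label{prop:FE}
Let $(a,b)$ be either $(d,\sum k_i)$ or $(k_1,d)$. Fix all of the entries except $a$, and write $m_a=m(d;k_1,\ldots,k_r)$, with $m_a=0$ for $a<0$.
\begin{enumerate}
\item If $b$ is odd, then $m_a=m_{b-1-a}$ for all $a\in\ZZ$.
\item If $b$ is even, then $m_a+m_{b-1-a}$ is independent of $a\in\ZZ$.
\end{enumerate}
\end{proposition}

\begin{proof}
Each instance involves finitely many of the numbers $m_a$. By generic base change, we may compute them $\ell$-adically over a finite field $\FF_q$ of large characteristic, with $q\equiv1\bmod4$. Let $\chi$ be the quadratic character and $\psi$ a nontrivial additive character. Let $\tau$ be their Gauss sum, so that $\tau^2=q$.

Write the space as $A_a\times X$. Let $G$ be $\prod G_i$ in the first case and $F$ in the second. This is a polynomial of degree $b$ depending on a point of $X$. Let $E\to X$ be the bundle of algebras $\FF_q[x]/(G)$. Let $t$ be the trace function of the intersection complex on $E$ which is generically given by $\chi(\operatorname{Nm}e)$ times $\chi$ of the remaining resultants.

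The map $E^\times\times A_a\to E$, $(\epsilon,P)\mapsto\epsilon P$, is smooth, because polynomials of degree $<a$ span $E/(P)$. Hence our complex pulls back to the intersection complex on $A_a\times X$ that defines $m_a$. Let $S_a$ be the sum of $t$ over $(A_a\times X)(\FF_q)$, and let $S_\varnothing$ be its sum over the zero section of $E$.

Identify $E$ with its dual by letting $\langle e,e'\rangle$ be the coefficient of $x^{b-1}$ in $ee'\bmod G$. If $G$ is squarefree, this equals $\operatorname{Tr}(ee'/G')$. The Hasse--Davenport relation and Stickelberger's formula for $\chi(\operatorname{disc}G)$ then give
\[
\sum_e\chi(\operatorname{Nm}e)\,\psi(\langle e,e'\rangle)=\tau^b\chi(\operatorname{Nm}e').
\]
The Fourier transform preserves simple perverse sheaves \cite{KL}, so $\widehat t=\tau^bt$ on all of $E$.

For $0\le a\le b$, the annihilator of the polynomials of degree $<a$ consists of those of degree $<b-a$. Also, $t(\kappa e)=\chi(\kappa)^bt(e)$ for $\kappa\in\FF_q^\times$. For $0\le a<b$, Poisson summation therefore gives
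\[
S_a=\begin{cases}
q^{a-(b-1)/2}\,S_{b-1-a}&\text{if $b$ is odd},\\[2pt]
q^{a-b/2}\Big(S_\varnothing+(q-1)\sum_{j<b-1-a}S_j-S_{b-1-a}\Big)&\text{if $b$ is even}.
\end{cases}
\]
For $a\ge b$ it gives $S_a=0$ if $b$ is odd, and $S_a=q^{a-b/2}S_\varnothing$ if $b$ is even.

These identities hold over every extension of $\FF_q$. So they are identities between virtual multisets of Frobenius eigenvalues. Replace each eigenvalue of weight $j$ by $(-1)^j$. The space $A_a\times X$ is a cone, so its compactly supported intersection cohomology in degree $j$ is pure of weight $j$. Hence $S_a$ becomes $m_a$, while $q$ becomes $1$. The proposition follows.
\end{proof}

Put $\beta=s_0s_1\alpha_2=\alpha_0+\alpha_1+\alpha_2$. Then $s_\beta=s_0s_1s_2s_1s_0$ and $\beta^\vee=2h_0+2h_1+h_2$.

\begin{lemma}\label{lem:anti}
The formal series $R\cdot\ch\M_r$ is anti-invariant under $W'$.
\end{lemma}

\begin{proof}
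Assign to $(d;k_1,\ldots,k_r)$ the weight \eqref{eq:weight}, with $g=(d-1)/2$. Then $s_0$ and $s_1$ act by $a\mapsto b-1-a$, in the two cases of Proposition \ref{prop:FE}. For $j\ge2$, the reflection $s_j$ exchanges $k_{j-1}$ and $k_j$. Let $\Xi_{\epsilon\epsilon'}$ be the generating series of the numbers $m$ with $d\equiv\epsilon$ and $\sum k_i\equiv\epsilon'$ modulo $2$. By \eqref{eq:m}, we have $\Xi_{10}=\ch\M_r$.

For each $i$ we have $R=(e^{\alpha_i/2}-e^{-\alpha_i/2})R_i$, where $R_i$ is $s_i$-invariant and has finite support on each $\alpha_i$-string. These two properties are preserved by products. Each $\Xi_{\epsilon\epsilon'}$ has them for $i\ge2$, and $\Xi_{10}$ has them for $i=1$, by Proposition \ref{prop:FE}(1). So $R\,\Xi_{10}$ is anti-invariant under $s_1,\ldots,s_r$, and $R\,\Xi_{01}$ is anti-invariant under $s_2$.

If $b$ is even, Proposition \ref{prop:FE}(2) shows that $m_{a+1}-m_{a-1}$ has finite support and is invariant under $a\mapsto b-1-a$. So $R(\Xi_{10}+\Xi_{00})$ is $s_0$-invariant, and $R(\Xi_{00}+\Xi_{01})$ is $s_1$-invariant. These reflections change the parity of $a$. Thus $s_0$ exchanges $R\,\Xi_{10}$ with $R\,\Xi_{00}$, and $s_1$ exchanges $R\,\Xi_{00}$ with $R\,\Xi_{01}$. It follows that $s_0s_1s_2s_1s_0$ changes the sign of $R\,\Xi_{10}$.
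\end{proof}

\subsection{Admissible weights}
We recall two theorems on a symmetrizable Kac--Moody algebra with Weyl group $W$. Call a real root $\gamma$ \emph{integral} for a rational weight $\mu$ if $\mu(\gamma^\vee)\in\ZZ$. Let $W^\mu$ be the group generated by the reflections in the integral roots. Suppose that $\mu+\rho$ is $W$-conjugate to a weight that is positive on every $h_i$, and that $(\mu+\rho)(\gamma^\vee)>0$ for every positive integral root $\gamma$. Then:
\begin{enumerate}
\item[(i)] every irreducible subquotient of the Verma module $M(\mu)$ has highest weight $w(\mu+\rho)-\rho$ for some $w\in W^\mu$ (Kac--Kazhdan \cite{KK}; see also \cite{DGK});
\item[(ii)] $R\cdot\ch L(\mu)=\sum_{w\in W^\mu}\sgn(w)e^{w(\mu+\rho)}$ (Kac--Wakimoto \cite[Theorem 1]{KW}).
\end{enumerate}

Let $Q$ be the root lattice of $\fg_r$. Let $\cA$ be the set of $\mu\in\Lambda+Q$ such that $\mu+\rho$ is positive on $h_1,\ldots,h_r$ and on $\beta^\vee$.

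\begin{lemma}\label{lem:adm}
Every $\mu\in\cA$ satisfies the hypotheses above, and $W^\mu=W'$.
\end{lemma}

\begin{proof}
Modulo integral weights, the $W$-orbit of $\mu$ has three elements. Their values on $(h_0,h_1)$ are $(\frac12,0)$, $(\frac12,\frac12)$ and $(0,\frac12)$, and their other values are integers. The reflection $s_0$ exchanges the first two, $s_1$ exchanges the last two, and the other $s_j$ act trivially. By Schreier's lemma and the braid relations, the stabilizer of the first is generated by $s_1,\ldots,s_r$ and $s_\beta$. So this stabilizer is $W'$. It contains $W^\mu$, and its generators are integral reflections. Hence $W^\mu=W'$.

Put $a_i=(\mu+\rho)(h_i)$, so that $a_0\in\frac12+\ZZ$. The weights $\mu+\rho$, $s_0(\mu+\rho)$ and $s_1s_0(\mu+\rho)$ have values
\[
(a_0,a_1,a_2),\qquad(-a_0,\ a_0+a_1,\ a_2),\qquad(a_1,\ -a_0-a_1,\ 2a_0+2a_1+a_2)
\]
on $(h_0,h_1,h_2)$, and the value $a_j$ on $h_j$ for $j\ge3$. Since $\mu\in\cA$, one of the three is positive on every $h_i$. So $\mu+\rho$ is positive on all positive real coroots except possibly $h_0$ and $h_0+h_1$, and these two are not integral.
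\end{proof}

In particular, for $\mu\in\cA$ and $1\ne w\in W'$, the weight $w(\mu+\rho)-\rho$ is not in $\cA$.

\subsection{Proof of Theorem B}
The weight spaces of $\M_r$ are finite-dimensional and its weights are $\le\Lambda$, so $\M_r$ lies in category $\mathcal O$. By Lemma \ref{lem:anti}, the support of $R\cdot\ch\M_r$ is a union of $W'$-orbits. Choose a maximal element of one orbit. It is nonnegative on $h_1,\ldots,h_r,\beta^\vee$ by maximality, and nonzero on them by anti-invariance. So it has the form $\mu+\rho$ with $\mu\in\cA$. By (ii), we conclude that
\[
\ch\M_r=\sum_{\mu\in\cA}c_\mu\ch L(\mu)
\]
for some integers $c_\mu$. The expansion of a character into irreducible characters is unique \cite[\S9.7]{Kac}. Hence every irreducible subquotient of $\M_r$ is $L(\mu)$ for some $\mu\in\cA$.

By (i) and the sentence after Lemma \ref{lem:adm}, a highest weight module whose irreducible subquotients all have this form is itself irreducible. Let $\M'$ be the sum of the irreducible submodules of $\M_r$. It contains every weight vector killed by all of the $e_i$.

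Suppose that $\M'\ne\M_r$. Choose a weight vector $x\notin\M'$ whose weight $\mu$ is maximal. Its image generates a copy of $L(\mu)$ in $\M_r/\M'$. Some $e_ix$ is a nonzero element of $\M'$, so it has nonzero image under a projection of $\M'$ onto an irreducible summand $L(\mu')$, where $\mu'>\mu$. There are only finitely many such summands. Each of them gives, by pushout, an extension
\[
0\to L(\mu')\to E\to L(\mu)\to0.
\]
If all of these extensions split, we could correct $x$ by an element of $\M'$ so that every $e_i$ kills it, which is impossible. So one of them is not split. Its contragredient dual is then a reducible module of highest weight $\mu'$, with composition factors $L(\mu')$ and $L(\mu)$. This contradicts the previous paragraph. Hence $\M_r$ is completely reducible.

By Howe duality, the weight vectors killed by $e_1,\ldots,e_r$ form the spaces $\Prim(g,V_\lambda)$, in the weights $\mu_{g,\lambda}$. Those also killed by $e_0$ form $\New(g,\lambda)$. This gives the decomposition. If $\New(g,\lambda)\ne0$, then $|\lambda|$ is even and $\mu_{g,\lambda}\in\cA$, so (ii) gives the character. Finally,
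\[
0<(\mu_{g,\lambda}+\rho)(\beta^\vee)=|\lambda|-\lambda_1'-\lambda_2'-2g+2,
\]
which is \eqref{eq:range}. \qed

\subsection{Proof of Corollary C}
(1) The operator $f_0$ commutes with $S_n$ and with contractions, so it maps $\Prim(g,V_\lambda)$ to $\Prim(g+1,V_\lambda)$. The operator $e_0$ is locally nilpotent. So a nonzero weight vector killed by $f_0$ would generate a finite-dimensional module for $e_0,h_0,f_0$. This is impossible, because the eigenvalues of $h_0$ on $\M_r$ lie in $\frac12+\ZZ$.

(2) Let $g\ge1$, so that $\lambda_i'\le g$ for all $i$. If $\lambda_1\le3$, then \eqref{eq:range} forces $g=1$ and $\lambda=(3)$, which has odd size. So $\M_2$ and $\M_3$ are equal to $L(\Lambda)$. For $r=3$, the weight $s_0(\Lambda+\rho)$ has coordinates $(\frac12,\frac12,1,1)$. This is the infinitesimal character of the Joseph ideal of $F_4$ \cite{Jos}. Since $\Lambda+\rho$ is dominant for $W'$, the annihilator of $L(\Lambda)$ is the maximal ideal with this infinitesimal character, which is the Joseph ideal. If $\lambda_1\le4$, then \eqref{eq:range} and parity force $\lambda=(4^g)$. In that case $\mu_{g,\lambda}$ agrees with $\Lambda$ on every $h_i$.

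(3) The map $\cH_g^w\to\cH_g$ is finite \'etale, so it suffices to treat $\cH_g^w$. Its coarse space is affine, so its inner cohomology lies in degree $2g-1$. The inner cohomology is a quotient of the image of $H_c^{2g-1}(\cH_g^w;V_\lambda)$ in $IH^{2g-1}(\Hbar_g;V_\lambda)$. Let $x$ be a class in that image, and view it in $IH_T^{2g-1}(A_{2g+1};V_\lambda)$ by \eqref{eq:cone}.

The class $x$ restricts to zero on the boundary of $\Hbar_g$. So $\se x$ vanishes on the complement of the line $\{((x-p)^{2g-1},p)\}$ in $A_{2g-1}\times\A^1$. This line has codimension $2g-1$, so restriction to its complement is injective on $IH_T^{2g-1}$. Hence $\se x=0$. Setting $\hbar=1$ is injective on classes of a fixed degree, so the image embeds into $\New(g,\lambda)$. \qed

\begin{example}
Let $r=3$. The roots $\alpha_1,\alpha_2,\alpha_3,\beta$ form a base of type $C_4$ for the integral roots, and $\Lambda+\rho$ has values $1,1,1,2$ on their coroots. So the numerator in Theorem B is the Weyl numerator of the eight-dimensional representation of $\mathfrak{sp}_8$. The positive roots of $F_4$ that are not integral are the eight roots $\alpha_0+\sum_{i\in S}\gamma_i$ with $S\subset\{1,2,3\}$. We obtain
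\[
\sum_{g,k_1,k_2,k_3}\dim\Prim\Big(g,\bigotimes_{i=1}^3\wedge^{k_i}V\Big)\,t^g\prod_{i=1}^3z_i^{g-k_i}
=\frac{1+t\sum_{i=1}^3(z_i+z_i^{-1})+t^2}{\prod\left(1-t\,z_1^{\pm1}z_2^{\pm1}z_3^{\pm1}\right)},
\]
where the product runs over the eight choices of signs. As a count of dimensions, this is implicit in the known formula for the multiple Dirichlet series of type $D_4$ \cite{CG,Saw}. Theorems A and B show in addition that all of these classes arise from the class of a point in genus zero.
\end{example}

\end{document}
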